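\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ul}{\underline}
\newcommand{\tk}{\tilde\kappa}
\newcommand{\J}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\title[The higher dimensional Benjamin--Ono equation]{Subcritical well-posedness for the higher dimensional Benjamin--Ono equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Benjamin--Ono equation, local well-posedness, multilinear Kakeya inequality}

\begin{document}

\begin{abstract}
We prove that $\partial_tu-\mathcal R_1\Delta u+u\partial_{x_1}u=0$ is locally well-posed in $H^s(\R^d)$, $d\ge2$, whenever $s>\max\{d/2-1,(d+4)/6\}$. The previous range was $s>(d+1)/2$. For $d\ge5$ the new range is the whole subcritical one, and norm inflation shows that it is optimal up to the endpoint. The proof replaces Strichartz estimates by the transport of mass and a trilinear Kakeya inequality.
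\end{abstract}

\maketitle

\section{Introduction}

We study real-valued solutions of the Cauchy problem
\begin{equation}\label{HBO}\tag{HBO}
\begin{cases}
\partial_tu-\mathcal R_1\Delta u+u\partial_{x_1}u=0,\qquad x\in\R^d,\\
u(0)=u_0,
\end{cases}
\end{equation}
where $d\ge2$ and $\mathcal R_1=-(-\Delta)^{-1/2}\partial_{x_1}$. The one dimensional analogue is the Benjamin--Ono equation, and the planar case is known as the Shrira equation. The scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$ preserves both the equation and the $\dot H^{d/2-1}$-norm.

Hickman, Linares, Ria\~no, Rogers and Wright \cite{HLRRW} combined sharp Strichartz estimates with the energy method. They obtained local well-posedness in $H^s$ for $s>(d+1)/2$ when $d\ge3$, and for $s>5/3$ when $d=2$. Schippa \cite{S} lowered the planar threshold to $3/2$, using bilinear estimates on frequency dependent time intervals. To our knowledge $s>(d+1)/2$, which is $3/2$ derivatives above scaling, has remained the best range.

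For the related Zakharov--Kuznetsov equation with $d\ge3$, Herr and Kinoshita \cite{HK} reached the full subcritical range by Picard iteration. That route is closed here, since the flow map of \eqref{HBO} is not $C^2$ in any $H^s$; see \cite{HLRRW}. The low frequencies act on the high frequencies as a large potential.

We keep this potential in the linear part of the equation and use only the way in which the resulting flow transports mass. The mass of a wave of frequency $N$ moves with nearly the group velocity. Its part in a frequency cube of side $\mu$ does so too, but with a source, and the sources have total size $N/\mu$. We prove a trilinear Kakeya inequality in which only the square root of this size appears. This is what allows the estimates to close.

\subsection{Main results}
Set
$$
s_d:=\max\Big\{\frac d2-1,\ \frac{d+4}6\Big\}.
$$

\begin{theorem}\label{main}
Let $d\ge2$, $s>s_d$ and $R_0>0$. There is $T=T(d,s,R_0)>0$ such that the smooth solution of \eqref{HBO} exists on $[0,T]$ whenever $u_0\in H^\infty(\R^d)$ and $\|u_0\|_{H^s}<R_0$. The map $u_0\mapsto u$ has a unique continuous extension
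$$
\{u_0\in H^s(\R^d):\|u_0\|_{H^s}<R_0\}\longrightarrow C([0,T];H^s(\R^d)).
$$
The resulting functions solve \eqref{HBO} as distributions, and any two of them satisfy
$$
\sup_{t\in[0,T]}\|u(t)-\tilde u(t)\|_{H^{s-1}}\le C(d,s,R_0)\|u_0-\tilde u_0\|_{H^{s-1}}.
$$
\end{theorem}

For $d\ge5$ we have $s_d=d/2-1$, and this number cannot be lowered.

\begin{prop}\label{ill}
Let $d\ge5$ and $1\le s<d/2-1$. For every $\eta>0$ there are a smooth solution of \eqref{HBO} and a time $t\in(0,\eta)$ with $\|u_0\|_{H^s}\le\eta$ and $\|u(t)\|_{H^s}\ge1/\eta$.
\end{prop}

We add some comments.
\begin{enumerate}
\item The thresholds compare as follows.
$$
\begin{array}{c|cccc}
d&2&3&4&\ge5\\ \hline
\text{\cite{HLRRW,S}}&3/2&2&5/2&(d+1)/2\\
\text{Theorem \ref{main}}&1&7/6&4/3&d/2-1
\end{array}
$$
We do not reach the scaling exponent when $d\le4$, nor the energy space $H^{1/2}$. The endpoint $s=d/2-1$ is also left open.
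\item As in \cite{S}, uniqueness is asserted among limits of smooth solutions. The solutions of \cite{HLRRW} are such limits, so they agree with ours.
\item Bilinear estimates based on density--flux identities are due to Planchon and Vega \cite{PV}, and were developed into a method for low regularity problems by Ifrim and Tataru; see for example \cite{IT}. Our Kakeya inequality adapts Guth's proof \cite{G} of the theorem of Bennett, Carbery and Tao \cite{BCT}, which allows Lipschitz curves. Kakeya-type inequalities for vector fields with controlled divergence have been studied before; see for example \cite{DP}. The broad--narrow decomposition is that of Bourgain and Guth \cite{BG}, and the spaces $U^2$, $V^2$ are taken from \cite{KT,HHK}.
\end{enumerate}

The next section introduces the linear flow and its conservation laws. The third contains the Kakeya inequality, and the fourth uses it to prove space--time estimates for the flow. Theorem \ref{main} is proved in the fifth section, and Proposition \ref{ill} in an appendix.

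\section{Transport of mass}

Write $x=(x_1,x')$, $D=-i\nabla$ and
$$
\omega(\xi)=\xi_1|\xi|,\qquad v(\xi)=\nabla\omega(\xi)=\Big(|\xi|+\frac{\xi_1^2}{|\xi|},\ \frac{\xi_1\xi'}{|\xi|}\Big),\qquad H=\nabla^2\omega.
$$
Replacing $u$ by $-u(t,-x_1,x')$ turns \eqref{HBO} into
\begin{equation}\label{eq}
\partial_tu+i\omega(D)u+\tfrac12\partial_1(u^2)=0.
\end{equation}
Fix $s>s_d$, $R\ge1$ and $T\le1$, and put $\nu=\min\{s-s_d,1/2\}$ and $\eps=\nu/100$. We will choose, in this order, large numbers $L$, $A$, $1/\delta$ depending on $d$ and $s$, and then $N_0$ depending also on $R$.

Two kinds of constants must be distinguished. Those in $C$, $O(\cdot)$ and the word \emph{comparable} depend only on $d$. Those in $\lesssim$ and $\sim$ may depend on $d$, $s$ and $R$.

\subsection{Tiles and averages}
Let $\psi_N(\xi)$, $N\in2^{\mathbb N_0}$, and $\dot\psi_P(\xi_1)$, $P\in2^{\mathbb Z}$, be even Littlewood--Paley partitions of unity. Only $P\le4N$ occurs in their products. Given $N$ and $P$, we set $\alpha=P/N$ and, for $0<M\le\delta N$,
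$$
M_1=\min\{M,\delta P\},\qquad\Box_M=[-M_1,M_1]\times[-M,M]^{d-1}.
$$
Cut $\psi_N\dot\psi_P$ smoothly into $O(\delta^{-d})$ pieces $\chi_\theta$ adapted to boundedly overlapping boxes $\xi_\theta+\Box_{\delta N}$, symmetrically under $\xi\mapsto-\xi$. We call $\theta=\xi_\theta+10\Box_{\delta N}$ a \emph{tile}, denote its parameters by $N_\theta$, $P_\theta$, and write $u_\theta=\chi_\theta(D)u$. On a tile, $|\xi_1|$ is comparable to $P$, and $|\xi|$ is comparable to $N$ if $N>1$.

For a kernel $\Phi$, let $\Phi_M(x)=M_1M^{d-1}\Phi(M_1x_1,Mx')$. We put $\av f_M=f*\phi_M$, where $\phi(x)=\prod_i\pi^{-1}(1+x_i^2)^{-1}$. If $f\ge0$, then $|\nabla\av f_M|\le CM\av f_M$, and $\av{\av f_M}_\mu$ is comparable to $\av f_\mu$ for $\mu\le M$. Moreover $\av f_M$ is \emph{slowly varying}:
$$
\av f_M(x+h)\le C\big(1+|(M_1h_1,Mh')|\big)^{2d}\av f_M(x).
$$
Hence its powers are reproduced, up to constants, by convolution with a positive rapidly decreasing kernel at the same or a finer scale.

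If $\widehat h$ is supported in a translate of $C\Box_M$, then $|h|^2\le C\av{|h|^2}_M$. If $\chi_\kappa$ are the translates of a bump adapted to $\Box_M$ by $\kappa\in M_1\mathbb Z\times M\mathbb Z^{d-1}$, then Parseval's identity gives
\begin{equation}\label{sq}
\sum_\kappa|\chi_\kappa(D)h|^2\le|h|^2*\Xi_M,\qquad\Xi\text{ rapidly decreasing}.
\end{equation}

\subsection{Currents}
A \emph{current} on $I\times\R^n$ is a nonnegative $\rho\in C(I;L^1)$, together with a flux $j$, such that
$$
\partial_t\rho+\dv j=m\in L^1(I\times\R^n).
$$
It has \emph{velocity in} a compact convex set $V$ if $j\in\rho V$. We call $m$ the source, and set $S(\rho)=\sup_t\|\rho(t)\|_{L^1}+\|m\|_{L^1}$. A \emph{stream} is a current with $I=\R$ and $m=0$, so that $S(\rho)$ is its mass. These notions are stable under sums, convolution with nonnegative kernels, and push-forward by linear surjections. Push-forwards will be underlined.

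\begin{lemma}\label{bil}
If $\rho_1,\rho_2$ are currents on $I\times\R$ with velocities in intervals at distance $\lambda>0$, then $\iint\rho_1\rho_2\le\lambda^{-1}S(\rho_1)S(\rho_2)$.
\end{lemma}

\begin{proof}
After mollifying, differentiate $\iint_{y<\tilde y}\rho_1(t,y)\rho_2(t,\tilde y)$ in time. The result is $\int(\rho_1j_2-j_1\rho_2)$ plus two source terms. The integrand has a fixed sign and modulus at least $\lambda\rho_1\rho_2$. Now integrate over $I$.
\end{proof}

Put $v_\theta=v(\xi_\theta)$ if $N_\theta>1$, and $v_\theta=0$ otherwise. A \emph{$\theta$-stream} is a stream on $\R\times\R^d$ whose velocity differs from $v_\theta$ by at most $C\delta N_\theta$ in the first component and $C\delta P_\theta$ in the others. Here $C$ is fixed so that Lemma \ref{maj} holds.

\subsection{The linear flow}
Write $\theta'\prec\theta$ if $N_\theta>N_0$, $N_{\theta'}\le\delta N_\theta$ and $P_{\theta'}\le\delta P_\theta$. Let $u\in C([0,T];H^\infty)$ be real, with $\|u(t)\|_{H^s}\le R$, and extend it by zero in time. For a tile $\theta$ with parameters $N,P$, define
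$$
W=\sum_{\theta'\prec\theta}u_{\theta'},\qquad W^\mu=\sum_{\theta'\prec\theta,\ N_{\theta'}\le\mu}u_{\theta'}.
$$
The function $W^\mu$ is real, with Fourier support in $2\Box_\mu$. Bernstein's inequality bounds it by $C_sR\mu^{1-\nu}$. Taking $N_0$ large, we therefore have
\begin{equation}\label{small}
\|W^\mu\|_{L^\infty}\le\delta\mu\qquad\text{for }N^{1/3}/A\le\mu\le\delta N.
\end{equation}
Let $p(\xi)$ be $|\xi_1|^{1/2}$ times a real bump which equals one on $\xi_\theta+5\Box_{\delta N}$ and is supported in $\theta$. We write $p$ also for $p(D)$. With $\pm$ the sign of $\xi_1$ on $\theta$, consider
\begin{equation}\label{flow}
\partial_tw+i\omega(D)w+\mathcal A_\theta w=0,\qquad\mathcal A_\theta=\pm i\,pWp.
\end{equation}
This defines a unitary flow $\mathcal U_\theta(t,t')$ on the $L^2$ functions with Fourier support in $\theta$. Solutions of \eqref{flow} are always taken in this space.

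Near $\theta$, if $N>1$, we have $|\partial^\gamma\omega|\le C_\gamma N^{2-|\gamma|}$, with an extra factor $\alpha$ when $\gamma_1=0$. So if $n$ is a unit vector with $n_1=O(\alpha)$, $k\ge2$ and $\zeta^1,\dots,\zeta^k\in\Box_M$, then
\begin{equation}\label{der}
|\nabla^{k+1}\omega(n,\zeta^1,\dots,\zeta^k)|\le C_kN^{1-k}(\alpha M^k+M_1M^{k-1})\le C_k\delta\alpha M.
\end{equation}

\begin{lemma}\label{flux}
Let $N>1$, $\mu\le\delta N$, $\|W^\mu\|_{L^\infty}\le\delta\mu$ and $\kappa\in\xi_\theta+11\Box_{\delta N}$. Suppose that $h$ has Fourier support in $\kappa+10\Box_\mu$ and
$$
\partial_th+i\omega(D)h\pm i\,pW^\mu ph=f.
$$
Then $\rho=\av{|h|^2}_\mu$ is a current with source $\av{2\operatorname{Re}\overline hf}_\mu$ and flux $j=(v(\kappa)+O(\mu))\rho$. Moreover $n\cdot j=(n\cdot v(\kappa)+O(\alpha\mu))\rho$ for every unit vector $n$ such that
\begin{equation}\label{good}
n_1=O(\alpha),\qquad n\cdot H(\kappa)\zeta=O(\alpha\mu)\quad\text{for }\zeta\in\Box_\mu.
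\end{equation}
\end{lemma}

\begin{proof}
For a real symbol $q$ we have
$$
\overline h\,q(D)\tilde h-\overline{q(D)h}\,\tilde h=-i\dv\Gamma_q(h,\tilde h),
$$
where $\Gamma_q$ is the sesquilinear multiplier with symbol $\int_0^1\nabla q(\xi+\tau(\tilde\xi-\xi))\,d\tau$. Since $W^\mu|ph|^2$ is real,
$$
\partial_t|h|^2+\dv\big(\Gamma_\omega(h,h)\pm2\operatorname{Re}\Gamma_p(h,W^\mu ph)\big)=2\operatorname{Re}\overline hf.
$$
On $\kappa+C\Box_\mu$, the symbol $\nabla\omega-v(\kappa)$ is $O(\mu)$, together with its derivatives at the scale of $\Box_\mu$. By \eqref{der} and \eqref{good}, its component along $n$ is $O(\alpha\mu)$ in the same sense. The corresponding kernels decrease rapidly at the dual scale. Thus $\Gamma_\omega(h,h)-v(\kappa)|h|^2$ is $O(\mu\rho)$, and its component along $n$ is $O(\alpha\mu\rho)$.

Similarly, $\partial_1p=O(\delta^{-1}P^{-1/2})$, $\nabla'p=O(\alpha\delta^{-1}P^{-1/2})$ and $\av{|W^\mu ph|^2}_\mu\le C\delta^2\mu^2P\rho$. So the first component of $\Gamma_p(h,W^\mu ph)$ is $O(\mu\rho)$ and the others are $O(\alpha\mu\rho)$. It remains to convolve with $\phi_\mu$.
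\end{proof}

For $w$ supported in $[0,T)$, let $\|w\|_\theta$ be the norm of $\mathcal U_\theta(0,t)w(t)$ in the space $U^2$ of \cite{HHK}. Thus $\|w\|_\theta$ is the infimum of $\sum|\lambda_k|$ over decompositions $w=\sum\lambda_ka_k$ into \emph{atoms}. An atom is a sum $\sum_i1_{I_i}w^i$, with disjoint intervals $I_i$ and solutions $w^i$ of \eqref{flow} satisfying $\sum_i\|w^i\|_{L^2_x}^2\le1$.

\begin{lemma}\label{maj}
If $N>1$ and $w$ solves \eqref{flow}, then $\av{|w|^2}_{\delta N}$ is a $\theta$-stream. For every tile and every $w$ with $\|w\|_\theta<\infty$, there is a $\theta$-stream $g\ge|w|^2$ of mass at most $C\|w\|_\theta^2$.
\end{lemma}

\begin{proof}
The first claim is Lemma \ref{flux} with $\mu=\delta N$, for then \eqref{good} holds for all $n\perp e_1$. It yields a majorant for each solution when $N>1$. When $N=1$ the flow is free, and the static function $\int_0^1(|w|^2+2|w||\partial_tw|)\,dt$ is a majorant on $[0,1]$. Finally, $|a|^2\le\sum_i|w^i|^2$ for an atom, and $|\sum\lambda_ka_k|^2\le(\sum|\lambda_k|)\sum|\lambda_k||a_k|^2$.
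\end{proof}

We call $u$ as above \emph{admissible} if each $|u_\theta|^2$ is majorized by a $\theta$-stream of mass at most $R^2N_\theta^{-2s}$. The admissible functions form a convex, translation invariant class. A \emph{$\theta$-wave} is a function with $\|w\|_\theta<\infty$ for the flow attached to some admissible $u$. Spatial translates of $\theta$-waves are $\theta$-waves, and their conjugates are $(-\theta)$-waves, with the same norms.

\section{A Kakeya inequality with sources}

In this section the spatial variables are $(y,z)\in\R^2$, and an underline denotes integration in $z$.

\begin{prop}\label{kak}
For each $\eps>0$ there is $\delta_1>0$ with the following property. Let $|I|\le3$, $|\beta|\le1$, $\Lambda\ge1$ and $0<\ell_0<1/2$. Let $\rho_1,\rho_2$ be currents on $I\times\R^2$ with velocities within $\delta_1$ of $(0,0)$ and $(\beta,1)$ respectively. Let $g$ be a stream with velocity within $\delta_1\Lambda$ of $(\Lambda,0)$, satisfying $|\nabla_{t,y,z}g|\le\ell_0^{-1}g$. Then
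$$
\int_{I\times\R^2}(g\rho_1\rho_2)^{1/2}\le C_\eps\ell_0^{-\eps}\big(S(\rho_1)E(\rho_2)+S(\rho_2)E(\rho_1)\big)^{1/2}.
$$
Here $E(\rho)=\int_{I\times\R}\ul\rho\,(k*\ul g)\,dydt$, and $k$ is a probability density on $\R$ depending only on $\eps$, $\ell_0$ and $\Lambda$.
\end{prop}

\begin{proof}
Let $J_1,J_2$ be the space--time fields $1_I(\rho_i,j_i)$, and let $J_3$ be that of $g$. Then $\dv J_3=0$, and $\dv J_i$ has total variation at most $2S(\rho_i)$ for $i=1,2$. We use coordinates $X$ in the basis $(1,0,0)$, $(1,\beta,1)$, $(\Lambda^{-1},1,0)$, which is bounded and has determinant $-1$. The $i$th component $\tau_i$ of $J_i$ is comparable to $\rho_1$, $\rho_2$, $\Lambda g$ respectively. The other components are bounded by $\gamma\tau_i$, where $\gamma=C\delta_1$.

Let $Q(X,\ell)=X+[-\ell,\ell]^3$ and define
$$
a_i(X,\ell)=\frac1\ell\int_{Q(X,\ell)}\tau_i,\qquad b_i(X,\ell)=|\dv J_i|(Q(X,\ell)),
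$$
as well as $\mathcal K(\ell)=\ell^{-3}\int(a_1a_2a_3)^{1/2}dX$. Since $g$ is essentially constant on cubes of side $\ell_0$, the Cauchy--Schwarz inequality bounds the integral in the statement by $C\Lambda^{-1/2}\mathcal K(\ell_0)$.

Let $\ell^*=\ell/\gamma$, let $X\in Q(X^0,\ell^*)$, and let $\pi_i$ omit the $i$th coordinate. Consider the tube
$$
\mathcal T=\{Y:|Y_i-X_i^0|\le2\ell^*,\ |\pi_i(Y-X)|_\infty\le5\ell\}.
$$
Apply the divergence theorem to truncated pyramids of slope $\gamma$, mollifying first. It shows that the flux of $J_i$ through a cross-section of $Q(X,\ell)$ is at most the flux through any cross-section of $\mathcal T$, plus $|\dv J_i|(\mathcal T)$. Hence $a_i(X,\ell)\le Ch_i(\pi_iX)$, where
$$
h_i=\frac1{\ell^*}\int_{\mathcal T}\tau_i+|\dv J_i|(\mathcal T),\qquad\int_{\pi_iQ(X^0,\ell^*)}h_i\le C\ell^2(a_i+b_i)(X^0,2\ell^*).
$$
By the Loomis--Whitney inequality,
$$
\ell^{-3}\int_{Q(X^0,\ell^*)}(a_1a_2a_3)^{1/2}(X,\ell)\,dX\le C\prod_{i=1}^3(a_i+b_i)^{1/2}(X^0,2\ell^*).
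$$
The left-hand side is also trivially at most $C_\gamma(a_1a_2a_3)^{1/2}(X^0,2\ell^*)$. We use the first bound if $b_1\le a_1$ and $b_2\le a_2$ at $(X^0,2\ell^*)$, and the second otherwise. Recalling that $b_3=0$ and integrating in $X^0$, we get
\begin{equation}\label{krec}
\mathcal K(\ell)\le C\mathcal K(2\ell^*)+C_\gamma\mathcal E(2\ell^*),\qquad\mathcal E(\ell):=\ell^{-3}\!\int\big(a_3(b_1a_2+a_1b_2)\big)^{1/2}dX.
\end{equation}

To estimate $\mathcal E$, note that $\ell^{-3}\int b_i\,dX\le CS(\rho_i)$. The one dimensional stream $\ul g$ has velocity comparable to $\Lambda$. Its flux past a point during a time $O(\ell)$ is therefore at most its mass, at any one of those times, within distance $O(\Lambda\ell)$ of the point. So, at the point $X$ with original coordinates $(t,y,z)$,
$$
a_3(X,2\ell)\le C\int_{|h|\le C\Lambda\ell}\ul g(t,y+h)\,dh.
$$
With $k_\ell$ the uniform probability density on $[-C\Lambda\ell,C\Lambda\ell]$, it follows that
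$$
\ell^{-3}\int a_ia_3\,dX\le C\Lambda E_\ell(\rho_i),\qquad E_\ell(\rho):=\int_{I\times\R}\ul\rho\,(k_\ell*\ul g).
$$
By Cauchy--Schwarz,
$$
\mathcal E(\ell)\le C\Lambda^{1/2}\big(S(\rho_1)E_\ell(\rho_2)+S(\rho_2)E_\ell(\rho_1)\big)^{1/2}.
$$
When $\ell\ge1$ the same bound holds for $\mathcal K(\ell)$, because then $\ell^{-3}\int a_1\,dX\le CS(\rho_1)$.

Iterate \eqref{krec} from $\ell_0$ until $\ell\ge1$. This takes at most $1+\log(1/\ell_0)/\log(2/\gamma)$ steps, so for small $\gamma$ the total loss is at most $C_\eps\ell_0^{-\eps}$. We take $k$ to be the average of the kernels $k_\ell$ that occur.
\end{proof}

\section{Space--time estimates for the linear flow}

Fix a tile $\theta$ with parameters $N>N_0$ and $P$; boxes and averages refer to these. We call $\theta'$ \emph{transversal} to $\theta$ if
$$
N_{\theta'}\le C_0N,\qquad P_{\theta'}\le C_0P,\qquad|v_{\theta'}-v_\theta|\ge N/C_0.
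$$
The large constant $C_0$ depends only on $d$, and is determined in the proof of Proposition \ref{tri}. Every $\theta'\prec\theta$ is transversal to $\theta$, since $\partial_1\omega\ge|\xi|$.

\begin{theorem}\label{key}
Let $w$ solve \eqref{flow} for an admissible $u$, with $\|w(0)\|_{L^2}=1$. Let $g$ be a $\theta'$-stream of unit mass, with $\theta'$ transversal to $\theta$. Then, for $1\le M\le\delta N$,
\begin{equation}\label{weighted}
\int_0^1\!\!\int\av g_M^{1/2}|w|^2\,dxdt\lesssim N^{-\nu/4}M^{s-1}(M/M_1)^{1/2}.
\end{equation}
Moreover,
\begin{equation}\label{L4}
\|w\|_{L^4([0,1]\times\R^d)}^2\lesssim N^{s-\nu/4}.
\end{equation}
\end{theorem}

The proof occupies the next four subsections. We write $Z_M=\av{|w|^2}_M$. By Lemma \ref{maj}, this is comparable to the $\theta$-stream $\av{Z_{\delta N}}_M$.

\subsection{Broad and narrow pairs}
For $N^{1/3}/A\le\mu\le\delta N$, take a partition of unity $\chi_\kappa$ as in \eqref{sq}, with $\chi_\kappa$ supported in $\kappa+\Box_\mu$. Set $w_\kappa=\chi_\kappa(D)w$ and $\rho_\kappa=\av{|w_\kappa|^2}_\mu$, so that $\sum\rho_\kappa\le CZ_\mu$. By \eqref{small}, Lemma \ref{flux} applies to $w_\kappa$, with
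\begin{equation}\label{fk}
f=\mp i\,p\big([\chi_\kappa(D),W^\mu]+\chi_\kappa(D)(W-W^\mu)\big)pw.
\end{equation}
Let $\Sigma\ge1$ be the least number such that
\begin{equation}\label{Sigma}
\sum_\kappa S(\rho_\kappa)\le\Sigma\,P/\mu_1\qquad\text{for all such }\mu.
\end{equation}
It is finite because $W$ is bounded. We will prove \eqref{weighted} with an extra factor $\Sigma^{1/2}$, and then deduce that $\Sigma\lesssim1$.

Now let $N^{1/3}\le M\le\delta N$ and $\mu=M/A$. Fix $b\in\R^d$ with $|b|\ge N/C_0$ and $b'=O(P)$, and put $\hat b=b/|b|$. For each $\kappa$, choose a subspace $\Pi_\kappa$ of dimension $d-2$ orthogonal to both $b$ and $(0,\kappa')$. With $\hat\kappa=\kappa/|\kappa|$ and $c=\kappa_1/|\kappa|$, we have
$$
H(\kappa)=e_1\otimes\hat\kappa+\hat\kappa\otimes e_1+c(\mathrm I-\hat\kappa\otimes\hat\kappa),
$$
and $|c|$ is comparable to $\alpha$. A unit vector $n\in\Pi_\kappa$ has $n_1=O(\alpha)$, because $|b_1|\ge N/(2C_0)$ when $\alpha$ is small. Since $n\cdot\hat\kappa=cn_1$, we find
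\begin{equation}\label{hess}
H(\kappa)n=O(\alpha),\qquad n\cdot H(\kappa)n=c\big(1+(2-c^2)n_1^2\big).
\end{equation}

Call a pair $(\kappa,\tk)$ with $\tk-\kappa\in3\Box_M$ \emph{broad} if $|n\cdot H(\kappa)(\tk-\kappa)|\ge L\alpha\mu$ for some unit $n\in\Pi_\kappa$, and \emph{narrow} otherwise. For a broad pair, \eqref{der}, \eqref{hess} and $\delta M\le\mu$ show that $n$ satisfies \eqref{good} at both $\kappa$ and $\tk$. They also give
\begin{equation}\label{sep}
\sigma:=|n\cdot(v(\tk)-v(\kappa))|\ge L\alpha\mu/2,\qquad|v(\tk)-v(\kappa)|\le CM.
\end{equation}

Let $\Psi$ be an even, nonnegative Schwartz function of integral one, positive on $[-1,1]^d$, with Fourier support in $[-1,1]^d$. Let $\psi$ be such a function on $\R$, and let $\lambda$ be the image of the measure $\mu\psi(\mu h)\,dh$ under $h\mapsto h\hat b$.

\begin{lemma}\label{bn}
Let either $\Theta=|w|^2*\Psi_M*\lambda$ and $k=1$, or $\Theta=|w|^2*\Psi_M$ and $k=2$. Then, pointwise,
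$$
(\Theta^2*\Psi_\mu)^{1/2}\le CL^{d/2}A^{k/2}Z_\mu+C\sum_{\mathrm{broad}}(\rho_\kappa\rho_{\tk})^{1/2}.
$$
\end{lemma}

\begin{proof}
Expand $|w|^2=\sum\overline{w_\kappa}w_{\tk}$. By slow variation, the contribution of a pair to $\Theta$ is $O((\rho_\kappa\rho_{\tk})^{1/2})$, which accounts for the broad pairs. The contribution vanishes unless $\zeta=\tk-\kappa\in3\Box_M$ and, when $k=1$, also $\zeta\cdot\hat b=O(\mu)$.

By \eqref{hess}, for a narrow pair the component of $\zeta$ in $\Pi_\kappa$ equals a bounded linear function of its component in $\Pi_\kappa^\perp$, up to an error $O(L\mu)$. The plane $\Pi_\kappa^\perp$ contains $\hat b$. So, for fixed $\kappa$, the contributing narrow $\zeta$ lie within $O(L\mu)$ of a $k$-dimensional disc of radius $O(M)$. If $\mu_1<\mu$, then $M_1=\mu_1$ and $\zeta_1$ takes $O(1)$ values. In all cases there are $O(L^dA^k)$ such lattice points.

Let $\Theta_\zeta$ collect the contributing narrow pairs with difference $\zeta$. Its Fourier support is in $\zeta+2\Box_\mu$, so
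$$
\Big|\sum_\zeta\Theta_\zeta\Big|^2*\Psi_\mu\le C\sum_\zeta|\Theta_\zeta|^2*\Psi_\mu.
$$
By Cauchy--Schwarz, $|\Theta_\zeta|^2\le CZ_\mu\sum\rho_\kappa$, the sum being over those $\kappa$ that occur in $\Theta_\zeta$. Hence $\sum_\zeta|\Theta_\zeta|^2\le CL^dA^kZ_\mu^2$, and slow variation finishes the proof.
\end{proof}

\subsection{Induction on scales}
Take $b=v_{\theta'}-v_\theta$, and set
$$
G_M=\av g_M^{1/2},\qquad I_M=[-M^{-1},1+M^{-1}],\qquad\J_M=\int_{I_M}\!\int G_MZ_M.
$$
Then $\J_M$ dominates the left-hand side of \eqref{weighted}. By slow variation, $G_M^2$ is at most $CM^{d-1}$ times its own push-forward under $x\mapsto\hat b\cdot x$. Lemma \ref{bil} and Cauchy--Schwarz then give
\begin{equation}\label{base}
\int_{I_M}\!\int G_M^2Z_M\lesssim M^{d-1}N^{-1},\qquad\J_M\lesssim M^{(d-1)/2}N^{-1/2}.
\end{equation}
For $M\le N^{1/3}$ this implies \eqref{weighted}, since $(M^3/N)^{1/2}\le M^\nu N^{-\nu/3}$.

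Suppose that $M\ge N^{1/3}$, and let $\mu=M/A$. The conservation law for $g$ gives
$$
|(\partial_t+v_{\theta'}\cdot\nabla)G_M^2|\le C\delta NMG_M^2,
$$
and likewise for $\av{Z_{\delta N}}_M$ with $v_\theta$. As $\delta A\le1$, both functions change by a bounded factor along these directions in a time $|\tau|\le(|b|\mu)^{-1}$. Therefore
$$
\J_M\le C\int_{I_\mu}\!\int G_M(t,x)Z_M(t,x-b\tau)\,dxdt.
$$
Average in $\tau$, and use $\av{G_M}_M\le CG_M\le CG_M*\Psi_M$. With $\Theta=|w|^2*\Psi_M*\lambda$, we obtain
$$
\J_M\le C\int_{I_\mu}\!\int G_M\Theta\le C\int_{I_\mu}\!\int G_\mu\,(\Theta^2*\Psi_\mu)^{1/2}.
$$
Lemma \ref{bn} now yields
\begin{equation}\label{rec}
\J_M\le CL^{d/2}A^{1/2}\J_\mu+C\mathcal B_\mu,\qquad\mathcal B_\mu:=\sum_{\mathrm{broad}}\int_{I_\mu}\!\int G_\mu(\rho_\kappa\rho_{\tk})^{1/2}.
\end{equation}

Fix a broad pair, and push the three densities forward to the plane spanned by $\hat b$ and $n$. By slow variation of $G_\mu$ and Cauchy--Schwarz, this costs a factor $C\mu^{(d-2)/2}$. In that plane use the moving coordinates
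$$
y=\frac{\hat b\cdot(x-tv(\kappa))}{CM},\qquad z=\pm\frac{n\cdot(x-tv(\kappa))}\sigma.
$$
By Lemma \ref{flux} and \eqref{sep}, the velocities of $\rho_\kappa$ and $\rho_{\tk}$ are within $O(1/L)$ of $(0,0)$ and of some $(\beta,1)$ with $|\beta|\le1$. The velocity of $G_\mu^2$ is $(|b|+O(\delta N))/(CM)$ in the $y$ direction. In the $z$ direction it is $O(\delta P/\sigma)$, because $n\perp b$ and $n_1=O(\alpha)$. Thus it is within $O(\delta A\Lambda)$ of $(\Lambda,0)$, where $\Lambda=|b|/(CM)\ge1$.

For $L$ large and $\delta$ small, Proposition \ref{kak} therefore applies with $\ell_0=N^{-3}$. Undoing the scaling, the contribution of the pair is
$$
\lesssim N^{3\eps}\mu^{(d-2)/2}(\alpha\mu)^{-1/2}\big(S(\rho_\kappa)E_{\tk}+S(\rho_{\tk})E_\kappa\big)^{1/2},\qquad E_\kappa=\iint\ul{\rho_\kappa}\,\big(k*\ul{G_\mu^2}\big).
$$
Here the push-forwards are under $x\mapsto\hat b\cdot x$, and the probability density $k$ is the same for all pairs. Since $\sum\rho_\kappa\le CZ_\mu$, Lemma \ref{bil} gives $\sum E_\kappa\lesssim N^{-1}$. Each $\kappa$ belongs to $O(A^d)$ pairs, so by Cauchy--Schwarz and \eqref{Sigma},
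$$
\mathcal B_\mu\lesssim\Sigma^{1/2}N^{3\eps}\mu^{(d-4)/2}(\mu/\mu_1)^{1/2}.
$$

Iterate \eqref{rec} until the scale falls below $N^{1/3}$, and then use \eqref{base}. We choose $A$ so large that $(CL^{d/2})^{\log N/\log A}\le N^\eps$. As $\mu/\mu_1\le M/M_1$, the outcome is
$$
\J_M\lesssim\Sigma^{1/2}N^{5\eps}(M/M_1)^{1/2}\max_{N^{1/3}/A\le\mu\le M}M^{1/2}\mu^{(d-5)/2}.
$$
The maximum is $M^{(d-4)/2}$ if $d\ge5$, and is $\lesssim M^{(d-2)/6}$ if $d<5$. In both cases the exponent is $s_d-1$. Since $M^\nu\ge N^{\nu/3}$, we have shown that for all $1\le M\le\delta N$,
\begin{equation}\label{cond}
\J_M\lesssim Y M^{s-1}(M/M_1)^{1/2},\qquad Y:=\Sigma^{1/2}N^{-\nu/4}.
\end{equation}

\subsection{The sources}
In \eqref{fk} we split $W$ into its pieces $U=u_{\theta'}$, and write $K=N_{\theta'}$. By admissibility there is a $\theta'$-stream $g$ of unit mass with
$$
|U|+K_1^{-1}|\partial_1U|+K^{-1}|\nabla'U|\lesssim K^{-s}G_K.
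$$
Put $h_\kappa=[\chi_\kappa(D),U]pw$ if $K\le\mu$, and $h_\kappa=\chi_\kappa(D)(Upw)$ if $K>\mu$. The contribution of $U$ to the sum of the $L^1$-norms of the sources is at most
$$
2\sum_\kappa\iint|w_\kappa||ph_\kappa|\lesssim P^{1/2}\iint Z_\mu^{1/2}\Big(\sum_\kappa|h_\kappa|^2\Big)^{1/2}=:\mathcal S.
$$
We will use that $|pw|^2\lesssim PZ_{\delta N}$.

Suppose that $K\le\mu$. Then $h_\kappa(x)$ is the value at $x$ of $\chi_\kappa(D)[(U-U(x))pw]$. By \eqref{sq}, the mean value theorem and $K/\mu\le K_1/\mu_1$,
$$
\sum_\kappa|h_\kappa|^2\lesssim PK^{-2s}(K_1/\mu_1)^2G_K^2Z_\mu.
$$
Since $\av{G_K}_\mu\le CG_K$, we deduce from \eqref{cond} that
$$
\mathcal S\lesssim PK^{-s}(K_1/\mu_1)\J_K\lesssim YP/\mu_1.
$$

Suppose that $K>\mu$. Then $G_K^2\le\mathcal VG_\mu^2$, where $\mathcal V=|\Box_K|/|\Box_\mu|$. By \eqref{sq},
$$
\sum_\kappa|h_\kappa|^2\lesssim K^{-2s}\mathcal V^{1/2}G_\mu\av{G_K|pw|^2}_\mu,
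$$
and so $\mathcal S\lesssim PK^{-s}(\mathcal V^{1/2}\J_\mu\J_K)^{1/2}$. From \eqref{cond} and $s>d/2-1$,
$$
\mathcal V^{1/2}\J_\mu\J_K\lesssim Y^2\frac{K^{2s}}{\mu\mu_1}\Big(\frac\mu K\Big)^{s-d/2+1}\le Y^2\frac{K^{2s}}{\mu_1^2}.
$$
Again $\mathcal S\lesssim YP/\mu_1$.

There are $\lesssim\log^2N$ tiles $\theta'\prec\theta$ with $P_{\theta'}\ge N^{-d-1}$. For the others we use $\mathcal S\lesssim P\|U\|_{L^\infty}\lesssim NP_{\theta'}^{1/2}K^{(d-1)/2}$, whose sum is $\lesssim1$. As $\sum\|\rho_\kappa(0)\|_{L^1}\le C$, we conclude that
$$
\Sigma\lesssim1+\Sigma^{1/2}N^{-\nu/4}\log^2N.
$$
Thus $\Sigma\lesssim1$, and \eqref{weighted} follows from \eqref{cond}.

\subsection{The $L^4$ estimate}
Take $b=Ne_1$, and let $\mathcal I_M$ be the norm of $Z_M$ in $L^2([0,1]\times\R^d)$. Then $\|w\|_{L^4}^2\le C\mathcal I_{\delta N}$, and trivially $\mathcal I_M\le CM^{d/2}$. Lemma \ref{bn} with $k=2$ gives
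$$
\mathcal I_M\le CL^{d/2}A\,\mathcal I_\mu+C\Big\|\sum_{\mathrm{broad}}(\rho_\kappa\rho_{\tk})^{1/2}\Big\|_{L^2}.
$$
Since $\Sigma\lesssim1$, we can split $[0,1]$ into $\lesssim P/\mu_1$ intervals on each of which $\sum S(\rho_\kappa)\lesssim1$. For a broad pair, push forward under $x\mapsto n\cdot x$, noting that $n\perp e_1$. By \eqref{sep} and Lemma \ref{bil}, on each interval we have
$$
\iint\rho_\kappa\rho_{\tk}\lesssim\mu_1\mu^{d-2}(\alpha\mu)^{-1}S(\rho_\kappa)S(\rho_{\tk}).
$$
Sum the square roots over the pairs, and then the squares over the intervals. This shows that the broad term is $\lesssim(N\mu^{d-3})^{1/2}$. Iterating as before,
$$
\mathcal I_{\delta N}\lesssim N^{2\eps}\max_{N^{1/3}/A\le\mu\le N}N^{3/2}\mu^{(d-5)/2}\lesssim N^{s_d+2\eps}.
$$
This proves \eqref{L4} and completes the proof of Theorem \ref{key}.\qed

\begin{cor}\label{waves}
Let $w$ be a $\theta$-wave of norm one, with $N=N_\theta>N_0$. Then \eqref{L4} holds, and
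\begin{equation}\label{mod}
\|e^{ih\omega(D)}w(t+h)-w(t)\|_{L^2_{t,x}}\lesssim|h|^{1/2}+N|h|,\qquad h\in\R.
\end{equation}
If $\tilde w$ is a $\theta'$-wave of norm one, with $\theta'$ transversal to $\theta$ and $K=N_{\theta'}$, then
\begin{equation}\label{www}
\iint|\tilde w||w|^2\lesssim N^{-\nu/4}K^{s-1}(1+K/P)^{1/2}.
\end{equation}
\end{cor}

\begin{proof}
It is enough to treat an atom $w=\sum1_{I_i}w^i$. Lemma \ref{maj} gives $|\tilde w|^2\lesssim\av g_M$, where $M=\min\{K,\delta N\}$ and $g$ is a $\theta'$-stream of unit mass. So \eqref{L4} and \eqref{www} follow from Theorem \ref{key} and $|w|^2\le\sum|w^i|^2$.

For \eqref{mod}, the times $t$ for which $t$ and $t+h$ do not lie in a common $I_i$ contribute $O(|h|^{1/2})$. By Duhamel's formula the remaining times contribute at most $|h|\|\mathcal A_\theta w\|_{L^2_{t,x}}$. Let $\theta''\prec\theta$. The first bound in \eqref{base} and Bernstein's inequality give
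$$
\|u_{\theta''}\,pw\|_{L^2_{t,x}}\lesssim P^{1/2}\min\big\{N_{\theta''}^{1/2-\nu}N^{-1/2},\ P_{\theta''}^{1/2}N^{(d-1)/2}\big\}.
$$
Summing in $\theta''$, we find $\|\mathcal A_\theta w\|_{L^2_{t,x}}\lesssim N$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We first classify the interactions of three comparable frequencies and prove a trilinear estimate for waves. This gives bounds for smooth solutions and their differences, from which the theorem follows by approximation.

\subsection{Trilinear estimates}
Given $\xi^1,\xi^2,\xi^3$ and parameters $N,Q$, we write $v^j=v(\xi^j)$ and define the normalized velocities $\tilde v^j=(v_1^j/N,(v^j)'/Q)$.

\begin{lemma}\label{geo}
For each $c_1>0$ there is $c_0=c_0(d,c_1)>0$ with the following property. Suppose that $\xi^1+\xi^2+\xi^3=0$, that $c_1N/3\le|\xi^j|\le3N$, and that $Q=\max|\xi^j_1|>0$. Then at least one of the following holds.
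\begin{enumerate}
\item[(a)] The points $\tilde v^j$ span a triangle of area at least $c_0$.
\item[(b)] For some $j$ and both $k\ne j$, we have $|\xi_1^k|\ge c_0Q$ and $|v^k-v^j|\ge c_0N$.
\item[(c)] $|\omega(\xi^1)+\omega(\xi^2)+\omega(\xi^3)|\ge c_0N^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Scale so that $N=1$, and write $\xi^j=(Qa_j,\eta^j)$ and $r_j=|\xi^j|$. Then $\sum a_j=0$, $\max|a_j|=1$ and
$$
\tilde v^j=(r_j+Q^2a_j^2/r_j,\ a_j\eta^j/r_j).
$$
If we allow $Q=0$, the parameters range over a compact set, on which the three conditions involve continuous functions. So it suffices to show that at each point one of them holds with some positive constant. Note that at most one $a_j$ vanishes.

Let $Q>0$, and suppose that $\sum a_jr_j=0$, since otherwise (c) holds. If $a_3=0$, then $r_1=r_2$, and so $|\eta^1|=|\eta^2|$. These are nonzero because $\xi^3\ne0$. Thus $(v^1)',(v^2)'\ne0=(v^3)'$, and (b) holds with $j=3$.

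If no $a_j$ vanishes and (b) fails, then $v^1=v^2=v^3$. With $x_j=(\xi_1^j/r_j)^2$, the ratio $|(v^j)'|^2/(v^j_1)^2$ equals $x_j(1-x_j)/(1+x_j)^2$. This takes each value at most twice, so we may assume that $x_1=x_2$. Then $v^1=v^2$ forces $r_1=r_2$ and $\xi^1=\pm\xi^2$. Hence $\xi^3=0$ or $v^3=2v^1$, which is a contradiction.

Now let $Q=0$, so that $v^j=(r_j,0)$ and $r_j=|\eta^j|$. If the $r_j$ all equal $r$, then the $\eta^j$ form an equilateral triangle. In that case (a) holds, because
$$
(\tilde v^2-\tilde v^1)\wedge(\tilde v^3-\tilde v^1)=\frac{a_1a_2+a_2a_3+a_3a_1}{r^2}\,\eta^1\wedge\eta^2=-\frac{\sum a_j^2}{2r^2}\,\eta^1\wedge\eta^2\ne0.
$$
Otherwise we may assume that $r_1\ne r_2,r_3$. If $a_2a_3\ne0$, then (b) holds with $j=1$. If, say, $a_3=0$ and $r_2\ne r_3$, then it holds with $j=3$. Finally, let $a_3=0$ and $r_2=r_3$. Then $\tilde v^2-\tilde v^3$ is nonzero and orthogonal to $e_1$, while $\tilde v^1-\tilde v^3$ is not orthogonal to $e_1$. So (a) holds.
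\end{proof}

For three tiles $\theta_j$, we now write $N=\max N_{\theta_j}$, $K=\min N_{\theta_j}$, $Q=\max P_{\theta_j}$ and $P_*=\min P_{\theta_j}$.

\begin{prop}\label{tri}
If $w_j$ are $\theta_j$-waves of norm one, attached to possibly different admissible functions, then
\begin{equation}\label{trieq}
\min\{K,Q\}\Big|\iint w_1w_2w_3\Big|\lesssim N^{-\nu/4}K^s.
\end{equation}
\end{prop}

\begin{proof}
By Bernstein's inequality,
\begin{equation}\label{crude}
\min\{K,Q\}\iint|w_1w_2w_3|\lesssim TN^{(d+1)/2}P_*^{1/2}\prod_j\|w_j\|_{L^\infty_tL^2_x},
\end{equation}
so we may assume that $N$ is large. We may also assume that $N_{\theta_3}=K$ and that there are $\xi^j\in\theta_j$ with sum zero. We replace $Q$ by the comparable number $\max|\xi_1^j|$, and replace $v^3$ by $0$ if $K=1$. Let $c_1=c_1(d)$ be small. We first treat two situations, and then show that they cover all but a nonresonant case.

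\emph{(i) One tile is transversal to the other two, which have $P\sim Q$ and frequency $\sim N$.} We apply
$$
\iint|w_1w_2w_3|\le\prod_{k\ne j}\Big(\iint|w_j||w_k|^2\Big)^{1/2},
$$
with $\theta_j$ the transversal tile. In our applications $N_{\theta_j}\sim K$. Then \eqref{trieq} follows from \eqref{www}, as $\min\{K,Q\}(1+K/Q)^{1/2}\lesssim K$.

\emph{(ii) The $\tilde v^j$ span a triangle of area at least $1/C$; if $K\le c_1N$, so do their projections to a plane containing $e_1$.} Take majorizing streams $g_j$ from Lemma \ref{maj}. Average $g_3$ at the scale dual to $[-Q,Q]\times[-K,K]^{d-1}$, after which it still majorizes $|w_3|^2$ up to a constant.

In the variable $\tilde x=(x_1/N,x'/Q)$, the velocities are $\tilde v^j+O(\delta)$. Choose a linear map onto $\R^2$, with singular values comparable to one, which sends $\tilde v^2-\tilde v^1$ to $(0,1)$ and $\tilde v^3-\tilde v^1$ to $(1,0)$. If $K\le c_1N$, we take it to factor through the given plane. Along the fibres, $g_3$ varies slowly at scale $\sim(KQ)^{-1}$.

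Apply Proposition \ref{kak} in a moving frame, with $\Lambda=1$, $\beta=0$ and $\ell_0=N^{-3}$, bounding $E$ by Lemma \ref{bil}. This gives
$$
\iint|w_1w_2w_3|\lesssim N^{3\eps}(NQ^{d-1})^{-1/2}(KQ)^{(d-2)/2}=N^{3\eps}K^{(d-2)/2}(NQ)^{-1/2}.
$$
Since $\min\{K,Q\}\le(KQ)^{1/2}$ and $(K/N)^{1/2}\le(K/N)^\nu$, we obtain \eqref{trieq}.

Suppose now that $K\le c_1N$. If $|\xi_1^1|,|\xi_1^2|\ge Q/4$, we are in situation (i) with $j=3$. Otherwise we may assume that $|\xi_1^2|<Q/4$. Then $|\xi_1^1|,|\xi_1^3|\ge3Q/4$, so $Q=O(K)$. Project to the plane spanned by $e_1$ and $(0,(\xi^1)')$. There $\tilde v^1-\tilde v^2$ has first component $O(c_1)$ and second component of modulus at least $1/3$. Also $\tilde v^3-\tilde v^2=(-|\xi^1|/N+O(c_1),O(1))$. For small $c_1$ we are in situation (ii).

Suppose that $K>c_1N$, and apply Lemma \ref{geo}. Case (a) is situation (ii). Case (b) is situation (i), provided that $C_0$ is large in terms of $c_0$ and $c_1$.

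In case (c), take a Schwartz function $k$ of integral one, at scale $N^{-2}$, with $\widehat k$ supported in $\{|\tau|\le c_0N^2/10\}$. Set
$$
w_j^\flat(t)=\int k(h)e^{ih\omega(D)}w_j(t+h)\,dh.
$$
Then $\iint w_1^\flat w_2^\flat w_3^\flat=0$ by the Fourier supports. By \eqref{mod}, $\|w_j-w_j^\flat\|_{L^2_{t,x}}\lesssim N^{-1}$. At frequency $\sim N$, the operator $e^{ih\omega(D)}$ has norm $\lesssim(1+N^2|h|)^{d+1}$ on $L^4$, so $w_j^\flat$ also satisfies \eqref{L4}. Replacing the $w_j$ by the $w_j^\flat$ one at a time and using H\"older's inequality, we get $|\iint w_1w_2w_3|\lesssim N^{-1}N^{s-\nu/4}$. This is \eqref{trieq}.
\end{proof}

\subsection{Nonlinear estimates}
For $F\in L^1([0,T];L^2)$ with Fourier support in $\theta$, extended by zero, put
$$
\mathcal D_\theta(F)=\Big\|\int_{-\infty}^t\mathcal U_\theta(0,t')F(t')\,dt'\Big\|_{U^2}\le\|F\|_{L^1_tL^2_x}.
$$
We use two facts from \cite{HHK} about the space $V^2$ of functions of bounded quadratic variation.

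First, by \cite[Theorem 2.8, Propositions 2.9 and 2.10]{HHK}, $\mathcal D_\theta(F)\le C\sup|\iint F\overline\varphi|$. The supremum is over right-continuous $\varphi$ supported in $[0,T)$, with Fourier support in $\theta$, such that $\mathcal U_\theta(0,t)\varphi(t)$ has $V^2$-norm at most one.

Second, by \cite[Proposition 2.5]{HHK}, for every $n$ such a $\varphi$ is the sum of $n$ bounded multiples of atoms and a remainder of size $O(2^{-n})$ in $L^\infty_tL^2_x$.

Take $n\sim\log N$ and use \eqref{crude} for the remainder. We see that \eqref{trieq} holds, with a factor $\log(2N)$, when one of the waves is replaced by $\overline\varphi$. A weighted geometric mean with \eqref{crude} then gives $c=c(d,s)>0$ such that
\begin{equation}\label{dual}
\min\{K,Q\}\Big|\iint w_1w_2\overline\varphi\Big|\lesssim T^c(P_*/N)^cN^{-2c}K^s\|w_1\|_{\theta_1}\|w_2\|_{\theta_2}.
\end{equation}
The factor $(P_*/N)^cN^{-c}$ is summable over all triples of tiles.

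Given the flows, write $\|f\|_{X^\sigma}^2=\sum_\theta N_\theta^{2\sigma}\|1_{[0,T)}f_\theta\|_\theta^2$ and
$$
F_\theta[f]=(\partial_t+i\omega(D)+\mathcal A_\theta)f_\theta\quad\text{on }[0,T].
$$
By Duhamel's formula,
\begin{equation}\label{duh}
\sup_{t\in[0,T]}\|f_\theta(t)\|_{L^2}\le\|1_{[0,T)}f_\theta\|_\theta\le\|f_\theta(0)\|_{L^2}+\mathcal D_\theta(F_\theta[f]).
\end{equation}
In particular all the $X^\sigma$-norms of a function in $C^1([0,T];H^\infty)$ are finite.

\begin{lemma}\label{nl}
Let $u$ and $\tilde u$ be admissible solutions of \eqref{eq}, each measured with its own flows. Then, for $\sigma\ge s$,
\begin{equation}\label{nl1}
\sum_\theta N_\theta^{\sigma+c}\mathcal D_\theta(F_\theta[u])\lesssim_\sigma T^c\|u\|_{X^s}\|u\|_{X^\sigma}.
\end{equation}
If $f=u-\tilde u$ is measured with the flows of $u_*=(u+\tilde u)/2$, then
\begin{equation}\label{nl2}
\sum_\theta N_\theta^{s-1}\mathcal D_\theta(F_\theta[f])\lesssim T^c\big(\|u\|_{X^s}+\|\tilde u\|_{X^s}\big)\|f\|_{X^{s-1}}.
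\end{equation}
\end{lemma}

\begin{proof}
Set $\mathcal C(W,h)=\mathcal A_\theta h_\theta-\partial_1(Wh)_\theta$. Since $(W^2)_\theta=0$, we have
$$
F_\theta[u]=\mathcal C(W,u)-\tfrac12\partial_1\big((u-W)^2\big)_\theta,\qquad F_\theta[f]=\mathcal C(W,f)-\partial_1\big((u_*-W)f\big)_\theta,
$$
where $W$ is formed from $u$ and $u_*$ respectively. Decompose the first input into tiles $\theta'$ and the second into tiles $\theta''$.

If $\eta$ is the frequency of $W$ and $\xi$ is that of the output, then the symbol of $\mathcal C$ is
$$
\pm i|\xi_1|^{1/2}|\xi_1-\eta_1|^{1/2}\chi_\theta(\xi-\eta)-i\xi_1\chi_\theta(\xi).
$$
It is $O(P_\theta)$, is smooth at the scale of the tile, and vanishes at $\eta=0$. So each piece of $\mathcal C$ is a superposition of products of translates of the inputs, with total weight
$$
\lesssim P_{\theta'}+P_\theta N_{\theta'}/N_\theta\lesssim\min\{K,Q\}.
$$
The other terms are such superpositions with total weight $\lesssim P_\theta\le Q$. Observe that $\theta'\not\prec\theta$ implies $P_\theta\lesssim N_{\theta'}$, and that always $P_\theta\lesssim N_\theta$.

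Thus every piece of $F_\theta[u]$ has weight $\lesssim\min\{K,Q\}$. Moreover,
$$
N_\theta^\sigma K^s\lesssim_\sigma\max\{N_{\theta'},N_{\theta''}\}^\sigma\min\{N_{\theta'},N_{\theta''}\}^s,
$$
so \eqref{nl1} follows by summing \eqref{dual}.

For \eqref{nl2}, note that $(u_*)_{\theta'}$ is the mean of two $\theta'$-waves. If $N_{\theta''}\gtrsim N_\theta$, the weight is again $\lesssim\min\{K,Q\}$. In that case $N_\theta^{s-1}K^s\lesssim N_{\theta''}^{s-1}N_{\theta'}^s$, because $s\ge1$. Otherwise $N_{\theta'}\sim N_\theta$ and $K=N_{\theta''}$. The weight is then $\lesssim(N_\theta/K)\min\{K,Q\}$, and
$$
N_\theta^{s-1}(N_\theta/K)K^s\sim N_{\theta''}^{s-1}N_{\theta'}^s.
$$
We conclude as before.
\end{proof}

\subsection{Existence}
By the classical theory, recalled in \cite[Sections 1 and 5]{HLRRW}, data in $H^\infty$ give a unique solution $u\in C([0,T^*);H^\infty)$, whose $H^{d+1}$-norm is unbounded if $T^*<\infty$. Let $\|u_0\|_{H^s}<R_0$, and take $R=C_{d,s}(R_0+1)$ with $C_{d,s}$ large. For $T<T^*$, $T\le1$, the flows \eqref{flow} are defined whatever the size of $u$, and we put
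$$
y(T)^2=\sum_\theta N_\theta^{2s}\mathcal D_\theta(1_{[0,T]}F_\theta[u])^2.
$$
The flows on $[0,T]$ do not change when $T$ is increased. Since $\mathcal D_\theta$ is dominated by the $L^1_tL^2_x$-norm, $y$ is continuous, and $y(0)=0$.

Suppose that $y(T)\le1$. Then \eqref{duh} bounds $\|u\|_{X^s}$ and $\sup_t\|u(t)\|_{H^s}$ by a multiple of $R_0+1$ that depends only on $d$ and $s$. By Lemma \ref{maj} and our choice of $R$, the function $u$ is admissible. So \eqref{nl1} gives $y(T)\lesssim T^c$. By continuity there is $T_0=T_0(d,s,R_0)$ such that $y(T)\le1$ whenever $T\le T_0$ and $T<T^*$.

Decreasing $T_0$, we can absorb the right-hand side of \eqref{nl1} with $\sigma=\max\{s,d+1\}$. This gives $\|u\|_{X^\sigma}\lesssim\|u_0\|_{H^\sigma}$, and hence $T^*>T_0$.

\subsection{Continuity of the flow map}
Decreasing $T_0$ once more, \eqref{duh} and \eqref{nl2} give the Lipschitz estimate in $H^{s-1}$ for smooth solutions. From \eqref{duh} and \eqref{nl1} we also have, for every $N$,
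$$
\sum_{N_\theta>N}N_\theta^{2s}\sup_{t\in[0,T_0]}\|u_\theta(t)\|_{L^2}^2\lesssim\sum_{N_\theta>N}N_\theta^{2s}\|(u_0)_\theta\|_{L^2}^2+N^{-2c}.
$$
Consider a sequence of smooth data in the ball which converges in $H^s$. The solutions are Cauchy in $C([0,T_0];H^{s-1})$, and their high frequency tails are uniformly small in $C([0,T_0];H^s)$. So they converge in the latter space. By density, the solution map has a unique continuous extension to the ball. The equation and the Lipschitz estimate pass to the limit.\qed

\section{Appendix: Ill-posedness below scaling}

We use the small dispersion method of Christ, Colliander and Tao \cite{CCT}. For norm inflation in related one dimensional equations, see Hur \cite{H}.

\begin{proof}[Proof of Proposition \ref{ill}]
Choose $\Phi\in C_c^\infty(\R^d)$ with $\partial_1\Phi\ge-1$ and $\Phi=-x_1$ on $[-1,1]^d$. For $0\le t<1$, the relation $U(t,x_1+t\Phi(x),x')=\Phi(x)$ defines a smooth, compactly supported solution of $\partial_tU+U\partial_1U=0$. Its $L^2$-norm is constant. On the other hand, $U=-x_1/(1-t)$ when $|x_1|\le1-t$ and $x'\in[-1,1]^{d-1}$. Hence $\|\partial_1U(t)\|_{L^2}^2\ge(1-t)^{-1}$. Since $s\ge1$, interpolation shows that $\|U(t)\|_{\dot H^s}\to\infty$ as $t\to1$. Fix $t_0<1$ with $\|U(t_0)\|_{\dot H^s}\ge2\eta^{-2}\|\Phi\|_{H^s}$.

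Let $U^\gamma$ solve $\partial_tU^\gamma-\gamma\mathcal R_1\Delta U^\gamma+U^\gamma\partial_1U^\gamma=0$ with datum $\Phi$. As $\mathcal R_1\Delta$ is skew-adjoint, the usual energy estimate shows that $e(t)=\|U^\gamma(t)-U(t)\|_{H^{d+1}}$ satisfies
$$
e'\le C_{\Phi,t_0}(e+e^2+\gamma),\qquad e(0)=0.
$$
So, for small $\gamma$, the solution $U^\gamma$ exists on $[0,t_0]$ and $\|U^\gamma(t_0)\|_{\dot H^s}\ge\eta^{-2}\|\Phi\|_{H^s}$.

For $\lambda\ge1$, set $a=\eta\lambda^{d/2-s}/\|\Phi\|_{H^s}$ and $\gamma=\lambda/a$. Then $u(t,x)=aU^\gamma(a\lambda t,\lambda x)$ solves \eqref{HBO}, with $\|u(0)\|_{H^s}\le\eta$. Since $s<d/2-1$, we have $\gamma\to0$ as $\lambda\to\infty$. For large $\lambda$, the time $t=t_0/(a\lambda)$ is less than $\eta$ and $\|u(t)\|_{H^s}\ge1/\eta$.
\end{proof}

\end{document}
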